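\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Equilibrium measures for Sinai billiards by counting]{Equilibrium measures for Sinai billiards\\ by counting itineraries}
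\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the collision map of a Sinai billiard with finite horizon, and a bounded piecewise H\"older potential $g$. Using transfer operators on anisotropic Banach spaces, Carrand proved that $g$ has a unique equilibrium state, which is Bernoulli, fully supported and adapted, provided that a sparse recurrence condition and a small singular pressure condition hold. We give a short proof by counting itineraries. We show that the partition sums grow at an exact exponential rate, and we derive the properties of the measure from this estimate. The argument only requires the pressure of $g$ to exceed $\sup g$. Sparse recurrence is used for adaptedness alone, and small singular pressure is not used. It follows that, on every finite horizon table, the measure of maximal entropy of the map is Bernoulli and that of the flow is unique.
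\end{abstract}

\maketitle

\section{Introduction}

\subsection{Billiards and equilibrium states}

Remove from the two-torus finitely many disjoint closed convex scatterers with $C^3$ boundaries of positive curvature, and call $Q$ the remaining table. A particle moves in $Q$ at unit speed and bounces elastically off the scatterers. This is the Sinai billiard flow \cite{S}. We always assume \emph{finite horizon}, meaning that every trajectory has a non-tangential collision. The collision map $T$ is a bijection of $M=\partial Q\times[-\pi/2,\pi/2]$, where a point $(r,\vf)$ records the position of a collision and the outgoing angle. This map is uniformly hyperbolic and preserves a smooth mixing measure. Tangential collisions make it discontinuous, so Bowen's theory of equilibrium states \cite{Bo} does not apply.

Baladi and Demers \cite{BD} constructed a measure of maximal entropy for $T$ under a condition of sparse recurrence to the singularities, and proved that it is unique and Bernoulli. Carrand \cite{Ca} extended their theorem to piecewise H\"older potentials with ``small singular pressure''. Baladi, Carrand and Demers \cite{BCD} deduced that the flow has a unique measure of maximal entropy, again under a recurrence condition. In \cite{BD,Ca} the measure is obtained from eigenvectors of a transfer operator on anisotropic Banach spaces. One then proves absolute continuity of holonomies, runs a Hopf argument, adapts the Bernoulli proof of Chernov and Haskell \cite{ChH}, and gets uniqueness from lower bounds on the measure of certain cells.

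Other approaches have appeared since. Carrand \cite{Ca2} studied existence through semicontinuity of the entropy, and Lima, Obata and Poletti \cite{LOP} proved that there is at most one adapted measure of maximal entropy. The work closest to ours is that of Climenhaga and Day \cite{CD}, who treat the zero potential on every finite horizon table. They code $T$ by a subshift and build the measure as a product of two Hausdorff measures. They obtain mixing from a Hopf argument and uniqueness from a nonuniform lower Gibbs property, and they leave the Bernoulli property open.

In this paper we reprove the main theorem of \cite{Ca}, under weaker hypotheses. We use no transfer operator, no measures on leaves, no Hopf argument, and no lower bound on the measure of individual cells.

\subsection{Statement of main results -- Organization of the paper}

Let $\cS_0=\{|\vf|=\pi/2\}$ and $\cS_{\pm n}=\bigcup_{i=0}^nT^{\mp i}\cS_0$. For $k,n\geq0$, let $\cM_{-k}^n$ be the set of connected components of $M\smallsetminus(\cS_{-k}\cup\cS_n)$. We call these components \emph{cells}. A function $g:M\to\mathbb R$ is \emph{piecewise H\"older} if it is H\"older continuous on each element of $\cM_{-1}^1$. This includes the potentials of \cite{Ca}, which are H\"older on the larger elements of $\cM_0^1$.

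Let $\cP$ be the partition of $M$ into the maximal connected sets on which $T$ and $T^{-1}$ are continuous. Put $\cP_0^n=\bigvee_{i=0}^nT^{-i}\cP$ and $S_ng=\sum_{i=0}^{n-1}g\circ T^i$. The pressure is defined as in \cite{Ca}.

\begin{definition}
$\displaystyle P_*(T,g)=\lim_{n\to\infty}\frac1n\log\sum_{A\in\cP_0^n}\sup_Ae^{S_ng}$.
\end{definition}

Fix $\vf_0<\pi/2$ and $n_0\geq1$, and call a collision \emph{$\vf_0$-grazing} if $|\vf|>\vf_0$. Let $s_0\in(0,1]$ be such that any $n_0$ consecutive collisions include at most $s_0n_0$ that are $\vf_0$-grazing. We write $\cN_\ve(\cdot)$ for the open $\ve$-neighbourhood. An invariant measure is \emph{$T$-adapted} if it integrates $|\log d(\cdot,\cS_{\pm1})|$.

\begin{theorem}\label{thm:main}
Let $g$ be a bounded piecewise H\"older potential with $P_*(T,g)>\sup g$. There is a $T$-invariant probability measure $\mu_g$ with the following properties.
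\begin{enumerate}
\item[(i)] For every $\gamma>0$ with $\gamma s_0\log2<P_*(T,g)-\sup g$ and every $k\in\mathbb Z$, there is $C_k$ such that
\[
\mu_g(\cN_\ve(\cS_k))\leq C_k|\log\ve|^{-\gamma},\qquad 0<\ve<1 .
\]
If $P_*(T,g)-\sup g>s_0\log2$, then $\gamma>1$ is allowed and $\mu_g$ is $T$-adapted.
\item[(ii)] We have $h_{\mu_g}(T)+\int g\dd\mu_g=P_*(T,g)$, while $h_\nu(T)+\int g\dd\nu<P_*(T,g)$ for every other $T$-invariant Borel probability measure $\nu$.
\item[(iii)] The measure $\mu_g$ is Bernoulli, and it is positive on nonempty open sets.
\end{enumerate}
\end{theorem}

Theorem~1.2 of \cite{Ca} assumes $P_*(T,g)-\sup g>s_0\log2$ together with one more hypothesis: a bound on $\sup g-\inf g$, or one of the small singular pressure conditions SSP.1 and SSP.2. All three versions are contained in Theorem~\ref{thm:main}. The case $g=0$ shows that the measure of \cite{CD} is always Bernoulli. Theorem~\ref{thm:main} is the combination of Proposition~\ref{prop:sing}, Corollary~\ref{cor:eq}, and Propositions~\ref{prop:support} and~\ref{prop:bern}.

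We also remove the recurrence condition from the existence and uniqueness statement of \cite{BCD}. The finer properties of the flow established in \cite[Section~7]{Ca} are not revisited here.

\begin{corollary}\label{cor:flow}
Every finite horizon Sinai billiard flow has a unique measure of maximal entropy.
\end{corollary}

Section~\ref{sec:coding} lists the classical facts about billiards that we use, and codes $T$ by a subshift, as in \cite{CD}. Section~\ref{sec:growth} proves that the partition sums are at most $Ce^{nP_*(T,g)}$. The ingredients, linear complexity and mixing of the smooth measure, are those of \cite{BD,Ca,CD}, and the splitting of a word into a good part and a light tail is in the spirit of \cite{CT}. By working with the running maximum of the partition sums, we avoid the fragmentation lemmas and the SSP conditions of \cite{Ca}.

Section~\ref{sec:measure} derives the theorem from this bound. Bowen's averaging \cite{Bo} gives a measure with an upper Gibbs estimate, which yields (i) by the same count of grazing collisions as in \cite{BD}. If there were two equilibrium states, we could switch from one to the other at many different times and produce too many itineraries. This type of argument is due to Pavlov \cite{Pa}, for systems with nonuniform specification. It only needs two words to be glued at a time, and it also gives total ergodicity and full support. Finally, the bound on the partition sums implies that the past and the future share a finite amount of information. Such a process is weak Bernoulli up to a period, by results of Bradley \cite{Br} and Berbee \cite{Be}, and we include a short proof of the case we need. Section~\ref{sec:flow} proves Corollary~\ref{cor:flow}.

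\section{Singularities, Coding and Topological Pressure}\label{sec:coding}

In this section we recall the standard geometry of $T$, draw two consequences for the shape of cells, and express the pressure in terms of words. The letters $C$ and $c$ denote positive constants that may change from line to line. The isometry $(r,\vf)\mapsto(r,-\vf)$ conjugates $T$ to $T^{-1}$, so each statement has a time-reversed version, which we use freely.

\subsection{Classical facts}

Let $\kappa$ be the curvature of $\partial Q$ and $\tau$ the free flight time. The unstable cone $\cC^u$ consists of the vectors whose slope $d\vf/dr$ lies in $[\kappa_{\min},\kappa_{\max}+1/\tau_{\min}]$, and the stable cone $\cC^s$ is its mirror image. Stable and unstable \emph{curves} are curves tangent to these cones. Their lengths are uniformly bounded.

The finite set $\cA=\cM_{-1}^1$ is our alphabet. For $w=a_0\dots a_{n-1}\in\cA^n$, put
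\[
[w]=\bigcap_{i=0}^{n-1}T^{-i}a_i,\qquad \langle w\rangle=T^{n-1}[w],\qquad |w|=n.
\]
Let $\cL_n$ be the set of words of length $n$ with $[w]\neq\emptyset$. Let $\cL_0$ consist of the empty word, and put $\cL=\bigcup_n\cL_n$. We use the following facts.

\begin{enumerate}
\item[(F1)] \emph{Hyperbolicity.} There is $\Lambda>1$ such that, if $v$ is vertical or has slope at least $-\kappa_{\min}/2$, then $DT^nv\in\cC^u$ and $|DT^nv|\geq c\Lambda^n|v|$ for $n\geq1$, off $\cS_n$. For $v\in\cC^u$ this is \cite[\S4.4]{CM}. The other directions enter $\cC^u$ after one step, with norm at least $c|v|$. Indeed, by \cite[(2.26)]{CM}, with $t=\kappa+s$ and primes referring to the next collision,
\[
DT(1,s)=-\frac1{\cos\vf'}\bigl(\tau t+\cos\vf,\ \kappa'(\tau t+\cos\vf)+t\cos\vf'\bigr).
\]

\item[(F2)] \emph{Singularity curves} \cite[\S4.9]{CM}. For $n\geq1$, the set $T^{-n}\cS_0$ is contained in finitely many compact stable curves. In particular $\cS_0\cap T^{-n}\cS_0$ is finite. The set $\cS_n$ is closed, and each point of $\cS_n\smallsetminus\cS_0$ lies on a piecewise smooth stable curve in $\cS_n$ that joins $\{\vf=\pi/2\}$ to $\{\vf=-\pi/2\}$.

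\item[(F3)] \emph{Cylinders are connected} \cite[Lemma~3.3]{BD}. The sets $[w]$, $w\in\cL_{n+1}$, are exactly the cells of $\cM_{-1}^{n+1}$. They are also exactly the nonempty interiors of the elements of $\cP_0^n$.

\item[(F4)] \emph{Linear complexity} \cite[Lemma~5.2]{Ch}. At most $Cn$ curves of $\cS_{\pm n}$ meet at any point. Hence there is $K$ such that no point lies in the closure of more than $Kn$ cells of $\cM_{-1}^n$.

\item[(F5)] \emph{Continuity on cells.} If $x,y$ lie in one cell of $\cM_0^1$, then $d(Tx,Ty)\leq Cd(x,y)^{1/2}$. If moreover $Tx$ is not $\vf_0$-grazing, then $d(Tx,Ty)\leq Cd(x,y)$. Indeed, unfolded to the plane, the two rays end on the same scatterer. The point where a line enters a scatterer is a $\frac12$-H\"older function of the line, and is smooth away from tangent lines. (Compare \cite[Exercise~4.50]{CM}.)

\item[(F6)] \emph{Unstable manifolds} \cite[\S4.11]{CM}. Let $x\notin\bigcup_n\cS_{-n}$, and let $A_n\in\cM_{-n}^0$ contain $x$. Then $\bigcap_n\overline{A_n}$ is a point or a compact arc. Without its endpoints, this arc is a $C^1$ unstable curve, the unstable manifold of $x$. Its open subarcs are also called unstable manifolds.

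\item[(F7)] \emph{Mixing.} For every nonempty open set $O$ and every $\delta>0$ there is $N$ with the following property. Let $W^u$ and $W^s$ be an unstable and a stable manifold of length at least $\delta$, and let $k,l\geq N$. Then some $p\in O\smallsetminus(\cS_{-k}\cup\cS_l)$ satisfies $T^{-k}p\in W^u$ and $T^lp\in W^s$.
\end{enumerate}

Fact (F7) is the usual consequence of the mixing of the smooth measure. By \cite[Theorem~5.70, Lemmas~7.87 and~7.90]{CM}, the set $O$ contains a rectangle such that, for $k,l\geq N$, a smooth component of $T^kW^u$ joins its two stable sides and a smooth component of $T^{-l}W^s$ joins its two unstable sides. These components meet at $p$. The same input is used in \cite[Propositions~5.5 and~7.11]{BD} and in \cite{Ca}.

\subsection{Shape of the cells}

\begin{lemma}\label{lem:thin}
Let $n\geq1$.
\begin{enumerate}
\item[(a)] Every cell of $\cM_{-n}^n$ has diameter at most $C\Lambda^{-n}$.
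\item[(b)] Let $k\geq0$, $A\in\cM_{-n}^0$ and $\Lambda^{-n}\leq\ve\leq1$. Then $A\cap\cN_\ve(\cS_k)$ is a union of at most $C_k$ sets of diameter at most $C\ve$, where $C_k$ depends only on $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $A\in\cM_{-n}^0$ to a connected set in the strip $\mathbb R\times[-\pi/2,\pi/2]$. Let $x,y\in A$ be such that the segment $[x,y]$ is vertical or has slope at most $\kappa_{\min}/2$. If it met $\cS_{-n}$, then by (F2) an unstable curve in $\cS_{-n}$ crossing the strip would separate $x$ from $y$. So it avoids $\cS_{-n}$. By (F1), $T^{-n}[x,y]$ is a stable curve of length at least $c\Lambda^n|x-y|$. Hence
\begin{equation}\label{eq:thin}
x,y\in A\quad\Longrightarrow\quad |x-y|\leq C\Lambda^{-n}\ \text{ or }\ [x,y]\text{ has slope greater than }\kappa_{\min}/2 .
\end{equation}
For a cell of $\cM_{-n}^n$, both \eqref{eq:thin} and its time reversal hold, which gives (a).

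By \eqref{eq:thin} the lift of $A$ has bounded diameter. So the part of $\cS_k$ within distance $\ve$ of it lies on at most $C_k$ lifted curves, each horizontal or stable. If $x,y\in A$ are $\ve$-close to the same curve, then $x-y$ is $2\ve$-close to a vector of slope in $[-C,0]$. Both alternatives in \eqref{eq:thin} then give $|x-y|\leq C\ve$.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $v_i\in\cL$ satisfy $|v_i|\to\infty$ and $\diam\langle v_i\rangle\geq\delta$. Along a subsequence, the closures of the $\langle v_i\rangle$ converge in the Hausdorff metric to an arc which, without its endpoints, is an unstable manifold of length at least $\delta$.
\end{lemma}

\begin{proof}
By (F3) we can pass to a subsequence converging to a compact connected set $W$ with $\diam W\geq\delta$. We may also assume that, for each $j$, all but finitely many $\langle v_i\rangle$ lie in a single cell $A_j\in\cM_{-j}^0$. Then $W\subset\bigcap_j\overline{A_j}$. By (F6) it suffices to find a point of $W$ outside $\bigcup_j\cS_{-j}$. As $W$ is uncountable, it is enough to show that each $W\cap\cS_{-j}$ is finite.

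By (F5), the map $T^{-j}:A_j\to T^{-j}A_j\in\cM_0^j$ extends to a homeomorphism $F$ between the closures. It sends $W\cap\cS_{-j}$ into $\cS_j$. For every $n$, the set $F(W)$ lies in the closure of $T^{-j}A_{j+n}$, hence in the closure of a cell of $\cM_{-n}^0$. By Lemma~\ref{lem:thin}(b), $F(W)\cap\cS_j$ is covered by $C_j$ sets of diameter $C\Lambda^{-n}$. Since $n$ is arbitrary, it is finite.
\end{proof}

\subsection{Coding and pressure}

Let $g$ be bounded and piecewise H\"older. The \emph{weight} of a word $w\in\cL_n$ is $Z(w)=\sup_{[w]}e^{S_ng}$, and the empty word has weight $1$. For $\cD\subset\cL_n$ put $Z(\cD)=\sum_{w\in\cD}Z(w)$, and let $Z_n=Z(\cL_n)$. If $x,y\in[w]$ and $0\leq i<n$, then $d(T^ix,T^iy)\leq C\Lambda^{-\min(i,n-i)}$ by Lemma~\ref{lem:thin}(a). So $S_ng$ varies by at most a constant on $[w]$, and
\begin{equation}\label{eq:mult}
Z(vw)\leq Z(v)Z(w)\leq CZ(vw)\qquad\text{whenever }vw\in\cL .
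\end{equation}
In particular $Z_{m+n}\leq Z_mZ_n$. Thus $P=\lim\frac1n\log Z_n$ exists, and $Z_n\geq e^{nP}$.

Let $X\subset\cA^{\mathbb Z}$ be the subshift with language $\cL$, and let $\sigma$ be the shift. For $\omega\in X$, the cells $\bigcap_{|i|<n}T^{-i}\omega_i\in\cM_{-n}^n$ shrink to a point $\Pi(\omega)\in M$, and the values of $g$ on them converge to a number $G(\omega)$. The maps $\Pi$ and $G$ are continuous, and
\begin{equation}\label{eq:G}
C^{-1}Z(w)\leq e^{S_nG(\omega)}\leq Z(w)\qquad\text{for }w=\omega_0\dots\omega_{n-1}.
\end{equation}
Put
\[
M'=M\smallsetminus\bigcup_{k\in\mathbb Z}\cS_k,\qquad X'=\{\omega\in X:\Pi(\sigma^i\omega)\notin\cS_{-1}\cup\cS_1\text{ for all }i\in\mathbb Z\}.
\]
If $\omega\in X'$, then $\Pi(\sigma^i\omega)\in\omega_i$, and $T\Pi(\sigma^i\omega)=\Pi(\sigma^{i+1}\omega)$ by continuity. So $\Pi:X'\to M'$ is a Borel conjugacy between $\sigma$ and $T$. Its inverse is the itinerary map, and $G=g\circ\Pi$ on $X'$.

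The next lemma shows that the singular orbits can be ignored.

\begin{lemma}\label{lem:pressure}
\begin{enumerate}
\item[(a)] A $T$-invariant probability measure carried by $M\smallsetminus M'$ has zero entropy.
\item[(b)] $P\leq P_*(T,g)\leq\max(P,\sup g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Poincar\'e recurrence, almost every orbit meets $\cS_0$ at least twice. By (F2) there are only countably many such orbits.

(b) The first inequality follows from (F3). For the second, fix $\eta>0$ and $L\geq1$. The set $F$ of points of $\cS_0$ that return to $\cS_0$ within $L$ steps is finite. Let $Y$ be the finite union of the periodic orbits that meet $F$. The orbit of a point $x\notin Y$ visits $F$ at most $\#F$ times. So there are at most $3n/L+C_L$ times $i\in[0,n]$ with $T^ix\in\cS_{-1}\cup\cS_1$. Between these times the orbit follows words of $\cL$. The element of $\cP_0^n$ containing $x$ is determined by these times, the elements of $\cP$ visited at these times, and these words. Since $Z_m\leq C_\eta e^{m(P+\eta)}$ for all $m$, we get
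\[
\sum_{A\in\cP_0^n}\sup_Ae^{S_ng}\leq\#Y\,e^{n\sup g}+e^{n(P+\eta)}\sum_{k\leq3n/L+C_L}\binom{n+1}kC^{k+1},
\]
where $C$ depends on $\eta$ but not on $L$. The exponential growth rate of the last sum tends to $0$ as $L\to\infty$. Let $n\to\infty$, then $L\to\infty$, then $\eta\to0$.
\end{proof}

For a probability measure $\nu$ on $X$, let $\nu(w)$ be the mass of the sequences that read $w$ from position $0$ on. Put $H_n(\nu)=-\sum_{w\in\cL_n}\nu(w)\log\nu(w)$. Let $\cD\subset\cL_n$ and $t=\nu(\cD)>0$. By \eqref{eq:G}, and Jensen's inequality on $\cD$ and on its complement,
\begin{equation}\label{eq:jensen}
H_n(\nu)+\int S_nG\dd\nu\leq\sum_{w\in\cL_n}\nu(w)\log\frac{Z(w)}{\nu(w)}\leq t\log Z(\cD)+(1-t)\log Z_n+\log2 .
\end{equation}
Taking $\cD=\cL_n$ shows that $h_\nu(\sigma^q)+\int S_qG\dd\nu\leq qP$ whenever $\nu$ is $\sigma^q$-invariant.

\section{Growth Lemma and Gluing Lemma}\label{sec:growth}

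This section bounds the partition sums (Proposition~\ref{prop:exact}). We first show that words whose cells stay small have little weight, and then that two words with large cells can be joined.

Until the end of Section~\ref{sec:measure} we assume $P_*(T,g)>\sup g$. Then $P=P_*(T,g)$ by Lemma~\ref{lem:pressure}(b). Subtracting a constant from $g$, we may assume that
\[
P=P_*(T,g)=0,\qquad \sup g=-\chi<0 .
\]

\subsection{Growth Lemma}

\begin{lemma}\label{lem:growth}
For every $\eta>0$ there are $\delta>0$ and $C$ with the following property. For all $E\subset M$ and $n\geq1$, there are at most $Ce^{\eta n}$ words $u_0\dots u_{n-1}$ such that the sets
\[
E_i=T^i\bigl(E\cap[u_0\dots u_i]\bigr),\qquad0\leq i<n,
\]
are all nonempty and of diameter less than $\delta$.
\end{lemma}

\begin{proof}
Choose $m$ with $K(m+1)\leq e^{\eta m}$. By (F4) and compactness, there is $\delta$ such that any set of diameter less than $\delta$ meets at most $e^{\eta m}$ cylinders of length $m+1$. The cylinder $[u_i\dots u_{i+m}]$ must meet $E_i$. So once $u_0\dots u_i$ is chosen, there are at most $e^{\eta m}$ choices for the next $m$ letters. The total is at most $(\#\cA)^me^{\eta n}$.
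\end{proof}

Fix the $\delta$ given by $\eta=\chi/2$. Call $w\in\cL$ \emph{$u$-large} if $\diam\langle w\rangle\geq\delta$, and \emph{$s$-large} if $\diam[w]\geq\delta$. The empty word counts as both. Let $\cL_n^u$ and $\cL_n^s$ be the sets of such words of length $n$.

Suppose that $v$ is the longest $u$-large prefix of $vu$. Lemma~\ref{lem:growth} applies to $u$ with $E=T\langle v\rangle$ (or $E=M$ if $v$ is empty), because then $E_i=\langle vu_0\dots u_i\rangle$. Since $Z(vu)\leq e^{-\chi|u|}Z(v)$, we obtain
\begin{equation}\label{eq:tail}
Z\bigl(\{w\in\cL_n:\text{the longest $u$-large prefix of $w$ has length }n-j\}\bigr)\leq Ce^{-\chi j/2}Z(\cL^u_{n-j}).
\end{equation}
The same estimate holds for $s$-large suffixes.

\subsection{Gluing Lemma}

\begin{lemma}\label{lem:glue}
For every nonempty word $z\in\cL$ there is $N\geq1$ such that, for each $n\geq N$, the following holds with some $m_0=m_0(n)$. If $v$ is $u$-large, $w$ is $s$-large and $|v|,|w|\geq m_0$, then $vuw\in\cL$ for some $u\in\cL_n$ containing $z$.
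\end{lemma}

\begin{proof}
Let $N_0\geq|z|$ be as in (F7) for $O=[z]$ and $\delta$, and put $N=2N_0$. Suppose the claim fails for some $n\geq N$. Then there are counterexamples $(v_i,w_i)$ with $|v_i|,|w_i|\to\infty$. By Lemma~\ref{lem:limit} we may assume that $\langle v_i\rangle$ and $[w_i]$ converge to the closures of an unstable manifold $W^u$ and a stable manifold $W^s$, both of length at least $\delta$.

Apply (F7) with $k=N_0$ and $l=n+1-N_0$, and put $x=T^{-k}p$. Then $x\in W^u\smallsetminus\cS_{n+1}$ and $T^{n+1}x\in W^s$. Moreover $Tx\in[u]$ for a word $u\in\cL_n$ containing $z$. The curves $W^u$ and $T^{-n-1}W^s$ cross transversally at $x$. Take a small curvilinear square $B$ around $x$, disjoint from $\cS_{n+1}$, in which these curves are the two midlines. Then $TB\subset[u]$.

The open connected set $\langle v_i\rangle$ contains a path that stays close to $W^u$ and runs from near one endpoint of $W^u$ to near the other. For large $i$, this path crosses $B$ between the two sides met by $W^u$. In the same way a path in $[w_i]$ crosses $T^{n+1}B$, and its preimage joins the other two sides of $B$. The two crossings meet at a point $y$, and
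\[
y\in\langle v_i\rangle,\qquad Ty\in[u],\qquad T^{n+1}y\in[w_i].
\]
Thus $v_iuw_i\in\cL$, a contradiction.
\end{proof}

\subsection{Exact exponential growth}

\begin{proposition}\label{prop:exact}
There is $C_0$ such that $1\leq Z_n\leq C_0$ for all $n$.
\end{proposition}

\begin{proof}
We already know that $Z_n\geq e^{nP}=1$. Put $Z_n^*=\max_{k\leq n}Z_k$. Summing \eqref{eq:tail} over $j$ gives
\[
Z_n^*\leq C\max_{k\leq n}Z(\cL_k^u),\qquad Z_n^*\leq C\max_{l\leq n}Z(\cL_l^s).
\]
Apply Lemma~\ref{lem:glue} with any $z$ and with gap $N$. By \eqref{eq:mult}, for $k,l\geq m_0(N)$,
\[
Z(\cL_k^u)Z(\cL_l^s)\leq CZ_{k+N+l}\leq CZ_NZ_{k+l}.
\]
If $k$ or $l$ is less than $m_0$, the left side is at most $Z_{m_0}^*Z_{k+l}^*$. Hence $(Z_n^*)^2\leq C_0Z_{2n}^*$ for some $C_0$ and all $n$. Iterating, we get $(Z_n^*/C_0)^{2^j}\leq Z^*_{2^jn}/C_0$. Since $P=0$, the right side is $e^{o(2^j)}$ as $j\to\infty$. Therefore $Z_n^*\leq C_0$.
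\end{proof}

\section{The measure $\mu_g$}\label{sec:measure}

We now construct an equilibrium state on $X$, move it to $M$, and prove the properties listed in Theorem~\ref{thm:main}. To get total ergodicity together with uniqueness, we treat all powers of $\sigma$ at once. For $q\geq1$, call $\nu$ a \emph{$q$-equilibrium} if it is a $\sigma^q$-invariant probability measure with $h_\nu(\sigma^q)+\int S_qG\dd\nu=0$. By \eqref{eq:jensen}, this is the largest possible value.

\subsection{Construction of $\mu_g$ -- Neighbourhoods of the singularities}

\begin{proposition}\label{prop:exist}
There is a $\sigma$-invariant probability measure $\mu$ on $X$ such that
\begin{equation}\label{eq:gibbs}
\mu(v)\leq C_0^2Z(v)\qquad\text{for all }v\in\cL .
\end{equation}
It is a $q$-equilibrium for every $q$.
\end{proposition}

\begin{proof}
For each $w\in\cL_n$ choose a sequence that reads $w$ from position $0$ on, and give it mass $Z(w)/Z_n$. Call the resulting measure $\nu_n$. Let $\mu$ be a weak limit point of $\frac1n\sum_{k<n}\sigma_*^k\nu_n$. It is invariant. If $k+|v|\leq n$, then
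\[
\sigma_*^k\nu_n(v)\leq Z_k\,Z(v)\,Z_{n-k-|v|}/Z_n\leq C_0^2Z(v),
\]
which gives \eqref{eq:gibbs}. By \eqref{eq:gibbs} and \eqref{eq:G}, $H_n(\mu)\geq-n\int G\dd\mu-C$. Hence $h_\mu(\sigma)+\int G\dd\mu\geq0$, and the second claim follows.
\end{proof}

Define $\mu_g=\Pi_*\mu$.

\begin{proposition}\label{prop:sing}
The measure $\mu_g$ satisfies Theorem~\ref{thm:main}(i). Moreover $\mu(X')=1$, so $\mu_g$ is $T$-invariant and $\Pi$ is an isomorphism from $(X,\sigma,\mu)$ to $(M,T,\mu_g)$.
\end{proposition}

\begin{proof}
We treat $k\geq0$, since the case $k<0$ is its time reversal. We may assume that $\ve$ is small. Choose $\eta\in(0,\chi)$ such that $\beta=\gamma s_0\log2/(\chi-\eta)$ is less than $1$, and let $\delta'$ be the scale that Lemma~\ref{lem:growth} gives for $\eta$. Put
\[
\ell=|\log\ve|,\qquad n=\Bigl\lceil\frac{\gamma\log\ell}{\chi-\eta}\Bigr\rceil,
\]
so that $2^{s_0n}\leq2\ell^\beta$. Choose $m$ with $\Lambda^{-m}\leq\ve$.

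Fix $v\in\cL_m$. By Lemma~\ref{lem:thin}(b), $T^m[v]\cap\cN_\ve(\cS_k)$ is a union of at most $C_k$ sets $E$ of diameter at most $C\ve$. Let $x,y\in E\cap[u_0\dots u_i]$ with $i<n$. At most $s_0(n+n_0)$ of the collisions $Tx,\dots,T^ix$ are $\vf_0$-grazing, and in (F5) only these cost a square root. Thus
\[
\log d(T^ix,T^iy)\leq n\log C+2^{-s_0(n+n_0)}\log(C\ve)\leq C\log\ell-c\,\ell^{1-\beta}.
\]
For small $\ve$ the right side is less than $\log\delta'$. So by Lemma~\ref{lem:growth}, there are at most $CC_ke^{\eta n}$ words $u\in\cL_n$ for which $T^m[vu]$ meets $\cN_\ve(\cS_k)$.

If $\Pi(\omega)$ lies in the open set $\cN_\ve(\cS_k)$, then $v=\omega_{-m}\dots\omega_{-1}$ and $u=\omega_0\dots\omega_{n-1}$ form such a pair. By \eqref{eq:gibbs} and Proposition~\ref{prop:exact},
\[
\mu_g(\cN_\ve(\cS_k))\leq CC_ke^{\eta n}\sum_{v\in\cL_m}Z(v)e^{-\chi n}\leq CC_ke^{-(\chi-\eta)n}\leq CC_k\ell^{-\gamma}.
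\]
Some $\gamma>0$ is always admissible. Hence $\mu_g(\cS_{\pm1})=0$, and so $\mu(X')=1$. If $\gamma>1$ is admissible, then $\int_1^\infty\mu_g(\cN_{e^{-t}}(\cS_{\pm1}))\dd t<\infty$, so $\mu_g$ is adapted.
\end{proof}

\subsection{Uniqueness -- Full support}

Let $\nu$ be a $q$-equilibrium and let $q$ divide $n$. Then $H_n(\nu)\geq\frac nqh_\nu(\sigma^q)$, so the left side of \eqref{eq:jensen} is nonnegative. With Proposition~\ref{prop:exact}, this gives
\begin{equation}\label{eq:heavy}
\cD\subset\cL_n,\quad\nu(\cD)\geq\tfrac12\qquad\Longrightarrow\qquad Z(\cD)\geq c_0:=(2C_0)^{-2}.
\end{equation}
Any two families of weight at least $c_0$ can be spliced together.

\begin{lemma}\label{lem:splice}
For every nonempty word $z\in\cL$ there are $J$ and $c_1>0$ such that the following holds for all large $k$ and $l$. Let $\cD\subset\cL_k$ and $\cE\subset\cL_l$ have weight at least $c_0$. Then there is $\cF\subset\cL_{k+l}$ with $Z(\cF)\geq c_1$ such that each word of $\cF$ is obtained from a concatenation $vw$, with $v\in\cD$ and $w\in\cE$, by replacing the $2J$ letters around the junction with a block containing $z$.
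\end{lemma}

\begin{proof}
Let $N$ be given by Lemma~\ref{lem:glue}. Consider the words of $\cL_k$ that have no $u$-large prefix of length between $k-J$ and $k-N$. Apply \eqref{eq:tail} to their first $k-N$ letters. By Proposition~\ref{prop:exact}, their total weight is at most $C\sum_{j>J-N}e^{-\chi j/2}$. Fix $J$ so that this bound, and its analogue for suffixes, is at most $c_0/2$.

Then for some $i\in[N,J]$, the words of $\cD$ whose prefix of length $k-i$ is $u$-large weigh at least $c_0/(2J)$. As $Z_i\leq C_0$, the set of these prefixes weighs at least $c_0/(2JC_0)$. Likewise, for some $i'\in[N,J]$, the $s$-large suffixes of length $l-i'$ of words of $\cE$ weigh at least $c_0/(2JC_0)$.

Use Lemma~\ref{lem:glue} to join each of these prefixes to each of these suffixes by a word of length $i+i'$ containing $z$. This is possible for large $k,l$, since $i+i'$ takes finitely many values. Distinct pairs give distinct words, and \eqref{eq:mult} bounds their total weight below by a constant depending only on $J$.
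\end{proof}

\begin{proposition}\label{prop:unique}
For every $q\geq1$, the measure $\mu$ is the only $q$-equilibrium, and it is ergodic for $\sigma^q$.
\end{proposition}

\begin{proof}
Almost every $\sigma^q$-ergodic component of a $q$-equilibrium is a $q$-equilibrium \cite[Theorem~8.4]{W}. So it suffices to rule out two distinct $\sigma^q$-ergodic $q$-equilibria $\nu_1$ and $\nu_2$. Choose a word $z$ with $3\theta:=|\nu_1(z)-\nu_2(z)|>0$. Take $J$ and $c_1$ from Lemma~\ref{lem:splice}, and fix an integer $R>1+C_0/c_1$.

Let $n$ be a large multiple of $q$. For $b\in\cL_n$, let $f(b)$ be $q/n$ times the number of occurrences of $z$ in $b$ at positions divisible by $q$. Cut longer words into consecutive blocks of length $n$. For $1\leq r<R$ put
\begin{align*}
\cD_r&=\{v\in\cL_{rn}:|f(b)-\nu_1(z)|<\theta\text{ for every block $b$ of }v\},\\
\cE_r&=\{w\in\cL_{(R-r)n}:|f(b)-\nu_2(z)|<\theta\text{ for every block $b$ of }w\}.
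\end{align*}
By the ergodic theorem, $\nu_1(\cD_r)\geq\frac12$ and $\nu_2(\cE_r)\geq\frac12$ for large $n$. By \eqref{eq:heavy}, Lemma~\ref{lem:splice} applies and gives families $\cF_r\subset\cL_{Rn}$ with $Z(\cF_r)\geq c_1$.

Splicing changes each $f(b)$ by at most $q(J+|z|)/n<\theta/2$. So in a word of $\cF_r$, the blocks with $f(b)$ closer to $\nu_1(z)$ than to $\nu_2(z)$ are exactly the first $r$. Hence the families $\cF_r$ are disjoint, and
\begin{equation}\label{eq:contra}
C_0\geq Z_{Rn}\geq\sum_{r=1}^{R-1}Z(\cF_r)\geq(R-1)c_1>C_0,
\end{equation}
which is absurd.
\end{proof}

\begin{corollary}\label{cor:eq}
The measure $\mu_g$ satisfies Theorem~\ref{thm:main}(ii).
\end{corollary}

\begin{proof}
The map $\nu\mapsto h_\nu(T)+\int g\dd\nu$ is affine, so we may consider separately the measures carried by $M'$ and those carried by its complement. The former lift to $X'$. By Propositions~\ref{prop:sing} and~\ref{prop:unique}, their value is $0$ if $\nu=\mu_g$ and is negative otherwise. For the latter, the value is at most $-\chi$ by Lemma~\ref{lem:pressure}(a).
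\end{proof}

\begin{proposition}\label{prop:support}
The measure $\mu_g$ is positive on nonempty open sets.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:thin}(a), every nonempty open set contains a cell $T^j[z]$ with $z\in\cL$, and $\mu_g(T^j[z])=\mu(z)$. Suppose that $\mu(z)=0$. Take $J$, $c_1$ and $R$ as in the proof of Proposition~\ref{prop:unique}, for this $z$. Let $\cD_r\subset\cL_{rn}$ and $\cE_r\subset\cL_{(R-r)n}$ consist of the words that do not contain $z$. These sets have $\mu$-measure $1$, so \eqref{eq:heavy} and Lemma~\ref{lem:splice} give families $\cF_r\subset\cL_{Rn}$ of weight at least $c_1$. A word of $\cF_r$ contains $z$, but only within distance $J+|z|$ of position $rn$. For large $n$ the $\cF_r$ are therefore disjoint, and we again reach the contradiction \eqref{eq:contra}.
\end{proof}

\subsection{Bernoulli property}

Let $\xi_a^b$ be the partition of $X$ according to the letters at positions $a\leq i<b$. We write $I(\alpha;\beta)=H(\alpha)-H(\alpha\mid\beta)$ for mutual information with respect to $\mu$, and $I(\alpha;\beta\mid\zeta)$ for its conditional version. We use three standard theorems.
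\begin{itemize}
\item The past tail $\cT=\bigcap_n\xi_{-\infty}^{-n}$ and the future tail $\bigcap_n\xi_n^\infty$ agree modulo null sets, both being the Pinsker algebra \cite[Chapter~18]{Gl}.
\item Pinsker's inequality: $\sum_{A\in\alpha,\,B\in\beta}|\mu(A\cap B)-\mu(A)\mu(B)|\leq\sqrt{2I(\alpha;\beta)}$.
\item If this sum, for $\alpha=\xi_{-m}^{-n}$ and $\beta=\xi_0^l$, tends to $0$ as $n\to\infty$ uniformly in $m$ and $l$, then the process is called \emph{weak Bernoulli}, and it is isomorphic to a Bernoulli shift \cite{FO}.
\end{itemize}

\begin{proposition}\label{prop:bern}
The process $(X,\sigma,\mu)$ is weak Bernoulli. Hence $(M,T,\mu_g)$ is Bernoulli.
\end{proposition}

\begin{proof}
Put $h=h_\mu(\sigma)=-\int G\dd\mu$ and $e_n=H_n(\mu)-nh$. Since $H_{n+1}(\mu)-H_n(\mu)\geq h$, the sequence $e_n$ is nondecreasing, with $e_0=0$. By \eqref{eq:jensen} and Proposition~\ref{prop:exact}, $e_n\leq\log(2C_0)$. So $e_n$ increases to a finite limit $e_\infty$. For $m\geq0$ and $0\leq k\leq l$,
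\begin{equation}\label{eq:info}
I(\xi_{-m}^0;\xi_k^l\mid\xi_0^k)=e_{m+k}+e_l-e_{m+l}-e_k\leq e_\infty-e_k .
\end{equation}

We first show that $\cT$ is trivial. Let $\zeta$ be a finite $\cT$-measurable partition. It is measurable with respect to both the past and the future. So the last two terms in
\[
H(\zeta)\leq I(\xi_{-m}^0;\xi_0^m)+H(\zeta\mid\xi_{-m}^0)+H(\zeta\mid\xi_0^m)
\]
tend to $0$ as $m\to\infty$. By \eqref{eq:info} with $k=0$, we get $H(\zeta)\leq e_\infty$. A nonatomic $\sigma$-algebra contains partitions of arbitrarily large entropy, so $\cT$ has an atom $A$. The sets $\sigma^{-i}A$ are atoms of the same measure, so $\sigma^{-q}A=A$ modulo null sets for some $q\geq1$. By Proposition~\ref{prop:unique}, $\mu(A)=1$.

Now let $m>n$ and $l\geq k$. The chain rule and \eqref{eq:info} give
\begin{align*}
I(\xi_{-m}^{-n};\xi_0^l)&\leq I(\xi_{-m}^{-n};\xi_0^k)+I(\xi_{-m}^0;\xi_k^l\mid\xi_0^k)\\
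&\leq\bigl(H(\xi_0^k)-H(\xi_0^k\mid\xi_{-\infty}^{-n})\bigr)+(e_\infty-e_k).
\end{align*}
The second bracket is small for large $k$. For fixed $k$, the first bracket tends to $0$ as $n\to\infty$, by the reverse martingale theorem and the triviality of $\cT$. The left side increases with $l$, so it tends to $0$ uniformly in $m$ and $l$. Pinsker's inequality completes the proof.
\end{proof}

\section{The Billiard Flow}\label{sec:flow}

The billiard flow is the suspension of $T$ under $\tau$. Its invariant probability measures are therefore the normalized lifts of the $T$-invariant ones. By Abramov's formula, the lift of $\nu$ has entropy $h_\nu(T)/\int\tau\dd\nu$.

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
Let $h_1$ be the supremum of $h_\nu(T)/\int\tau\dd\nu$ over the $T$-invariant probability measures $\nu$. It is finite because $h_\nu(T)\leq\log\#\cA$, and positive because the smooth measure has positive entropy. The potential $g=-h_1\tau$ is bounded, and it is piecewise H\"older by (F5). By the choice of $h_1$,
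\[
\sup_\nu\Bigl(h_\nu(T)+\int g\dd\nu\Bigr)=0,
\]
and $\nu$ attains this supremum exactly when its lift has maximal entropy. By Lemma~\ref{lem:pressure}(a) and \eqref{eq:jensen}, the supremum is at most $\max(P,\sup g)$. Since $\sup g=-h_1\tau_{\min}<0$, we get $P_*(T,g)\geq P\geq0>\sup g$. By Theorem~\ref{thm:main}(ii), exactly one measure attains the supremum.
\end{proof}

\begin{thebibliography}{BCD}

\bibitem[BCD]{BCD} V.~Baladi, J.~Carrand and M.~Demers, \emph{Measure of maximal entropy for finite horizon Sinai billiard flows}, Ann. H. Lebesgue 7 (2024); arXiv:2209.00982.

\bibitem[BD]{BD} V.~Baladi and M.~Demers, \emph{On the measure of maximal entropy for finite horizon Sinai billiard maps}, J. Amer. Math. Soc. 33 (2020), 381--449.

\bibitem[Be]{Be} H.~Berbee, \emph{Periodicity and absolute regularity}, Israel J. Math. 55 (1986), 289--304.

\bibitem[Bo]{Bo} R.~Bowen, \emph{Some systems with unique equilibrium states}, Math. Systems Theory 8 (1974/75), 193--202.

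\bibitem[Br]{Br} R.~C.~Bradley, \emph{On the strong mixing and weak Bernoulli conditions}, Z. Wahrsch. Verw. Gebiete 51 (1980), 49--54.

\bibitem[Ca1]{Ca} J.~Carrand, \emph{A family of natural equilibrium measures for Sinai billiard flows}, arXiv:2208.14444.

\bibitem[Ca2]{Ca2} J.~Carrand, \emph{A direct proof of the existence of MME for finite horizon Sinai billiards}, arXiv:2403.13626.

\bibitem[Ch]{Ch} N.~Chernov, \emph{Sinai billiards under small external forces}, Ann. Henri Poincar\'e 2 (2001), 197--236.

\bibitem[ChH]{ChH} N.~Chernov and C.~Haskell, \emph{Nonuniformly hyperbolic K-systems are Bernoulli}, Ergodic Theory Dynam. Systems 16 (1996), 19--44.

\bibitem[CM]{CM} N.~Chernov and R.~Markarian, \emph{Chaotic Billiards}, Math. Surveys Monogr. 127, Amer. Math. Soc., 2006.

\bibitem[CD]{CD} V.~Climenhaga and J.~Day, \emph{Every finite horizon Sinai billiard map has a unique measure of maximal entropy}, arXiv:2604.25881.

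\bibitem[CT]{CT} V.~Climenhaga and D.~J.~Thompson, \emph{Equilibrium states beyond specification and the Bowen property}, J. Lond. Math. Soc. 87 (2013), 401--427.

\bibitem[FO]{FO} N.~A.~Friedman and D.~S.~Ornstein, \emph{On isomorphism of weak Bernoulli transformations}, Adv. Math. 5 (1970), 365--394.

\bibitem[Gl]{Gl} E.~Glasner, \emph{Ergodic Theory via Joinings}, Math. Surveys Monogr. 101, Amer. Math. Soc., 2003.

\bibitem[LOP]{LOP} Y.~Lima, D.~Obata and M.~Poletti, \emph{Measures of maximal entropy for non-uniformly hyperbolic maps}, arXiv:2405.04676.

\bibitem[Pa]{Pa} R.~Pavlov, \emph{On non-uniform specification and uniqueness of the equilibrium state in expansive systems}, Nonlinearity 32 (2019); arXiv:1702.02870.

\bibitem[S]{S} Ya.~G.~Sinai, \emph{Dynamical systems with elastic reflections}, Russian Math. Surveys 25 (1970), 137--189.

\bibitem[W]{W} P.~Walters, \emph{An Introduction to Ergodic Theory}, Grad. Texts in Math. 79, Springer, 1982.

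\end{thebibliography}

\end{document}
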